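\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\val}{val}
\title{A Szemer\'edi--Trotter Theorem Governed by Subfields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of positive characteristic. We show that $m$ points and
$n$ lines in $k^2$ have
$O_\varepsilon((mn)^{2/3+\varepsilon}+m+n+\Phi_k(m,n))$ incidences, where
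$\Phi_k$ is an explicit function of the orders of the finite subfields of
$k$. Apart from the $\varepsilon$, this is optimal in every such field
throughout the nontrivial range of $m$ and $n$. Over $\F_{p^e}$ with $e$
fixed, the $\varepsilon$ can be removed. In particular, $N$ points and $N$
lines have $O_\varepsilon(N^{4/3+\varepsilon}+N^2/2^e)$ incidences over
$\F_{2^e}$ with $e$ prime, and $O_{q,\varepsilon}(N^{4/3+\varepsilon})$
incidences over $\F_q(t)$. The proof uses the polynomial method to find a
multi-affine relation among Frobenius twists of the configuration, and
recovers a subfield from that relation.
\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic $p>0$. For a set $P$ of $m\ge1$ points
and a set $\LL$ of $n\ge1$ lines in $k^2$, put
\[
 I(P,\LL):=|\{(v,\ell)\in P\times\LL:v\in\ell\}|.
\]
The notation $A\lesssim B$ means $A=O(B)$, with subscripts listing the
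parameters on which the constant depends, and $A\asymp B$ means
$A\lesssim B\lesssim A$. If $k$ is infinite, $1/|k|$ is read as $0$.

In the real plane, Szemer\'edi and Trotter \cite{ST} showed that there are
$O((mn)^{2/3}+m+n)$ incidences. Lewko \cite{Lew} recently proved that in
characteristic $p$
\begin{equation}\label{eq:lewko}
 I(P,\LL)\le3(mn)^{2/3}+m+n+2mn/p,
\end{equation}
and Miao and Xie \cite{MX} independently found a bound of the same order.
Yu \cite{Yu} then showed that if $m\le n$ and $p^{2j-2}\le n<p^{2j}$, then
\begin{equation}\label{eq:yu}
 I(P,\LL)\lesssim(mn)^{2/3}+n+p^{j-1}m+mn/p^j.
\end{equation}
This is optimal when $k$ is algebraically closed. However, both estimates
depend on $k$ only through $p$. When $p$ is bounded and $m=n=N$, neither
improves on the Cauchy--Schwarz bound $O(N^{3/2})$.

We determine how the answer depends on the field. Define
\begin{equation}\label{eq:Phi}
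 \Phi_k(m,n):=\max_{\F_q\subseteq k}\ \max_{a,b\ge1}\
 \min\Bigl\{mq^a,\ nq^b,\ \frac{mn}{q^{a+b-1}}\Bigr\},
\end{equation}
where $\F_q$ runs over the finite subfields of $k$ and $a,b$ over the
positive integers.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ and every field $k$ of characteristic $p>0$,
\begin{equation}\label{eq:main}
 I(P,\LL)\lesssim_\varepsilon(mn)^{2/3+\varepsilon}+m+n+\Phi_k(m,n).
\end{equation}
If $p\ge(mn)^\varepsilon$, then
\begin{equation}\label{eq:exact}
 I(P,\LL)\lesssim_\varepsilon(mn)^{2/3}+m+n+\Phi_k(m,n).
\end{equation}
\end{theorem}

The constants do not depend on $k$ or $p$. Section~\ref{sec:examples} shows
that the right side of \eqref{eq:exact} is attained, up to an absolute
constant, whenever $m^{1/2}\le n\le m^2$ and $m,n\le|k|^2$. If $n<m^{1/2}$
or $n>m^2$, Cauchy--Schwarz already gives $O(m+n)$. Over $\F_{p^e}$ we may
apply \eqref{eq:exact} with $\varepsilon=1/(5e)$, so in the former range the
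maximum number of incidences is determined up to a factor depending only on
$e$.

We have $\Phi_k\le mn/p$, so the case $\varepsilon=1/6$ recovers the order of
\eqref{eq:lewko}. We also have $\Phi_k\le p^{j-1}m+mn/p^j$ for every $j$,
since either $q^a\le p^{j-1}$ or $q^a\ge p^j$. The gain is largest when $k$
has few subfields. The three quantities in \eqref{eq:Phi} have geometric mean
$q^{1/3}(mn)^{2/3}$, which gives the following.

\begin{corollary}\label{cor:few}
If every finite proper subfield of $k$ has at most $q_0$ elements, then
\[
 I(P,\LL)\lesssim_\varepsilon
 (mn)^{2/3+\varepsilon}+q_0^{1/3}(mn)^{2/3}+m+n+\frac{mn}{|k|}.
\]
\end{corollary}

This applies with $q_0=2$ to $\F_{2^e}$ for $e$ prime, and with $q_0=q$ to
$\F_q(t)$ and $\F_q((t))$. Our constants come from a compactness argument and
are not explicit. We do not know whether the $\varepsilon$ can be removed from
\eqref{eq:main} in general.

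Earlier bounds that take account of subfields followed the sum-product
approach of Bourgain, Katz, and Tao \cite{BKT}. Jones \cite{Jones} and
Mohammadi \cite{Moh} obtained small power savings over general finite fields
under non-concentration hypotheses. Vinh's bound $mn/|k|+\sqrt{|k|mn}$
\cite{Vinh} is nontrivial for $m=n=N$ only when $N>|k|$. Over $\F_q(t)$, Bays
and Martin \cite{BM} obtained a power saving using valuations. Tartarotti
\cite{Tar} proved the explicit bound $O_q(m^{8/9}n^{5/9}+m+n)$, whose
balanced exponent is $13/9$. Corollary~\ref{cor:few} lowers this to
$4/3+\varepsilon$.

Our proof starts from Lewko's interpolation with a slope variable, but allows
degrees far above $p$. If there are too many incidences, the interpolating
polynomials have a fixed irreducible factor. This factor relates the lines to
a Frobenius twist of the points, and it divides every other such relation of
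comparable degree. We introduce further twists as independent variables until
the relation has degree one in each of them. A submodularity argument then
shows that the twists are powers of a single automorphism of $k$. Its fixed
field is the subfield in \eqref{eq:Phi}.

Section~\ref{sec:warmup} illustrates this structure in an example.
Sections~\ref{sec:expansion}--\ref{sec:relation} construct the relation, and
Section~\ref{sec:proof} finds the subfield. One algebraic lemma is deferred to
Appendix~\ref{app}. Section~\ref{sec:applications} gives a sum-product
estimate.

\section*{Attribution}

The interpolation and the passage from incidences to multiplicities in
Section~\ref{sec:multiplicity} are Lewko's \cite{Lew}. Parts (a) and (b) of
Lemma~\ref{lem:mult} are essentially due to Miao and Xie \cite{MX}. Part (c)
extends both methods by Hasse derivatives, an idea used earlier by Yu
\cite{Yu}. Lemma~\ref{lem:expander} is a variant of the sublinear expanders
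of Koml\'os and Szemer\'edi \cite{KS}. Lemma~\ref{lem:ruled} draws on the
flecnode argument of Guth and Katz \cite{GK} and on the theory of orders of
contact in characteristic $p$ \cite{SV}. Appendix~\ref{app} uses the Frobenius
roots that define test ideals \cite{BMS}.

In Section~\ref{sec:proof}, Step~2 is modeled on the linear Kneser theorem of
Hou, Leung, and Xiang \cite{HLX} and the splitting theorem of Lovitz and
Petrov \cite{LP}. Step~3 uses the Lindstr\"om valuation \cite{BDP,Car}, and
Step~4 adapts the linearization argument of Pillay and Ziegler \cite{PZ}.

\section{A warm-up over a function field}\label{sec:warmup}

Let $k=\F_q(t)$, and let $V_j$ be the space of polynomials in $t$ of degree
less than $j$. Take
\[
 P=V_b\times V_{a+b-1},\qquad
 \LL=\{y=zx+w:z\in V_a,\ w\in V_{a+b-1}\}.
\]
Each point is on $q^a$ lines and each line has $q^b$ points. All three
quantities in \eqref{eq:Phi} equal the number of incidences.

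The monic polynomial with root set $V_{a+b-1}$ has the form
$\sum_{j<a+b}c_jT^{q^j}$. On $V_a$, the function $z^{q^j}$ agrees with a
linear combination $L_j$ of $z,z^q,\dots,z^{q^{a-1}}$. Hence
\[
 \sum_{i<a}c_iw^{q^i}+\sum_{a\le j<a+b}c_j\bigl(y^{q^j}-L_jx^{q^j}\bigr)=0
\]
at every incidence. The left side is affine in each of the pairs
$(z^{q^i},w^{q^i})$ and $(x^{q^j},y^{q^j})$, and the exponents reveal the
subfield $\F_q$. We will find a relation of this kind in any putative
counterexample to Theorem~\ref{thm:main}.

\section{The expansion lemma}\label{sec:expansion}

Suppose that \eqref{eq:main} or \eqref{eq:exact} fails for some
$\varepsilon$. Then there is a sequence of fields and configurations for which
the ratio of the left side to the right side tends to infinity. Until the end
of Section~\ref{sec:proof}, all objects depend on the index of this sequence,
which we suppress. Implied constants are independent of the index, assertions
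are made for large indices, and we pass to subsequences freely.

Put $I:=I(P,\LL)$, $r:=I/m$, $s:=I/n$, and $K:=r^2s^2/I$. In either case
\begin{equation}\label{eq:hyp}
 r,s,K\to\infty,\qquad\max\{K,p\}\ge I^\varepsilon.
\end{equation}
It suffices to find a subfield $\F_q\subseteq k$ and integers $a,b\ge1$ with
\begin{equation}\label{eq:goal}
 r\lesssim q^a,\qquad s\lesssim q^b,\qquad q^{a+b-1}\lesssim I/(rs),
\end{equation}
since these inequalities give the contradiction $I\lesssim\Phi_k(m,n)$.

For $V\subseteq P\sqcup\LL$, let $I(V)$ count the incidences within $V$, and
define the weight $W(V):=r|V\cap P|+s|V\cap\LL|$.

\begin{lemma}\label{lem:expander}
In proving \eqref{eq:goal} we may assume that $r,s$ and $K=r^2s^2/I$ satisfy
\eqref{eq:hyp} and, in place of $r=I/m$ and $s=I/n$, the following.
\begin{enumerate}
\item[(E1)] Every point is on at least $r$ lines, and every line has at least
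$s$ points.
\item[(E2)] $rm+sn\le I$, and $I(V)\le2W(V)$ for every $V$.
\item[(E3)] For every partition $V_1\sqcup V_2$ of $P\sqcup\LL$, there are
$\gtrsim K^{-1/10}\min\{W(V_1),W(V_2)\}$ incidences between $V_1$ and $V_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The total weight is $2I$. Put $\phi(t):=t+t(t/2I)^{1/10}$, and choose a
nonempty $V$ maximizing $\lambda:=I(V)/\phi(W(V))$. Then $\lambda\ge1/4$. We
replace the configuration by $V$, and $r,s$ by $\lambda r,\lambda s$. The new
form of \eqref{eq:goal} implies the old one.

Since $\phi'\ge1$, comparing $V$ with $V$ minus one element gives (E1). The
bounds $t\le\phi(t)\le2t$ on $[0,2I]$ give (E2). The new value of $K$ is
\[
 K'=\frac{\lambda^4r^2s^2}{I(V)}\ge\frac K{256}\cdot\frac{2I}{W(V)}.
\]
Thus \eqref{eq:hyp} persists after halving $\varepsilon$, and
$W(V)/2I\ge1/K'$. If $V=V_1\sqcup V_2$ with $W(V_1)=tW(V)$, maximality shows
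that the number of incidences between the parts is at least
\[
 \lambda W(V)\,(W(V)/2I)^{1/10}\bigl(1-t^{11/10}-(1-t)^{11/10}\bigr).
\]
By concavity the last factor is $\gtrsim\min\{t,1-t\}$, proving (E3).
\end{proof}

Replace $k$ by the perfect closure of $k(t)$, which has the same finite
subfields. After a linear change of coordinates, no line is vertical. Let $Z$
be the set of incidences. An incidence has coordinates $(x,y,z,w)$, where
$(x,y)$ is its point and $y=zx+w$ is its line. The duality
\begin{equation}\label{eq:duality}
 (x,y,z,w)\mapsto(z,-w,x,-y)
\end{equation}
exchanges points and lines, so we may assume $sn\ge rm$. By (E1) we have
$m\ge r(s-1)$ and $n\ge s(r-1)$. With (E2), this gives
\begin{equation}\label{eq:sizes}
 n\asymp I/s=r^2s/K,\qquad K\lesssim\min\{r,s\}.
\end{equation}

Call $Z'\subseteq Z$ \emph{$\theta$-rigid} if it contains either all or at
most $\theta r$ of the incidences at each point, and either all or at most
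$\theta s$ of the incidences on each line.

\begin{lemma}\label{lem:rigid}
\textup{(a)} A $\theta$-rigid set $Z'\ne Z$ has
$|Z'|\lesssim\theta K^{1/10}I$.

\textup{(b)} If $o(K^{-1/10}I)$ edges are deleted from the incidence graph,
some connected component still has $\gtrsim I$ edges.
\end{lemma}

\begin{proof}
(a) Let $V_1$ consist of the points and lines all of whose incidences lie in
$Z'$. Its complement $V_2$ is nonempty. At most $\theta W(V_2)$ elements of
$Z'$ meet $V_2$, and they include every incidence between $V_1$ and $V_2$. We
may assume that $\theta K^{1/10}$ is small. Then (E3) forces
$W(V_1)\lesssim\theta K^{1/10}W(V_2)$, and (E2) gives
$|Z'|\le2W(V_1)+\theta W(V_2)\lesssim\theta K^{1/10}I$.

(b) By (E3), no union of components has between one third and two thirds of
the total weight. Hence one component has more than two thirds of it. By (E1)
and (E2), this component has at least $I/6-o(I)$ edges.
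\end{proof}

\section{The multiplicity lemma}\label{sec:multiplicity}

A polynomial $S(x,y,z)$ has \emph{type} $(d,e)$ if $\deg_{x,y}S\le d$ and
$\deg_zS\le e$. Let $\LL(S)$ be the set of lines $y=\alpha x+\alpha'$ of $\LL$
for which $S(x,\alpha x+\alpha',\alpha)$ is the zero polynomial. Each line
imposes $d+1$ linear conditions on $(e+1)\binom{d+2}2$ coefficients. Thus a
nonzero $S$ of type $(d,e)$ with $\LL(S)=\LL$ exists whenever
\begin{equation}\label{eq:interpolation}
 (d+2)(e+1)>2n.
\end{equation}
Put $w=y-zx$. Let $Q(S)$ be the largest power $Q\ge1$ of $p$ such that $S$ is
a polynomial in $x^Q,z,w$, with $Q(S)=\infty$ if $S$ is a polynomial in $z,w$.

\begin{lemma}\label{lem:mult}
Let $S$ be irreducible of type $(d,e)$ over an extension $F$ of $k$. Let
$Q=Q(S)$ and $\LL'\subseteq\LL(S)$.
\begin{enumerate}
\item[(a)] If $T$ has type $(d',e')$ and $S\nmid T$, then
$|\LL(S)\cap\LL(T)|\le de'+d'e$.
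\item[(b)] If $Q=\infty$, then $I(P,\LL')\le me+|\LL'|$.
\item[(c)] If $Q<\infty$, then $|\LL'|\le d(2e+Q)$ and
$I(P,\LL')\le m(e+Q)+2d^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The polynomials $S,T$ are coprime in $F(x)[y,z]$. Distinct common lines
give distinct common zeros $(\alpha x+\alpha',\alpha)$. Apply B\'ezout's
theorem in $\mathbb P^1\times\mathbb P^1$.

(b) As a polynomial in $z,w$, the total degree of $S$ is at most $e$, since
its top homogeneous part survives as the leading term in $z$ after the
substitution $w=y-zx$. The lines through $v=(v_1,v_2)$ form the line
$w=v_2-v_1z$ of the $(z,w)$-plane. For all but at most one $v$, this line
meets the irreducible curve $S=0$ in at most $e$ points.

(c) Write $S=G(x^Q,z,w)$. Then $G(X,z,w)$ is irreducible and $G_X\ne0$. The
polynomial $G_X(x^Q,z,w)$ is the coefficient of $t^Q$ in $S(x+t,y+zt,z)$. It
therefore has type $(d,e+Q)$ and vanishes on the lines of $\LL(S)$. It is not
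divisible by $S$, so (a) gives the first bound.

Suppose that $v$ is on $e+\mu_v$ lines of $\LL'$, with $\mu_v>0$. The
coefficient of $t^j$ in $S(v_1+t,v_2+zt,z)$ has degree at most $e+j$ in $z$
and vanishes at the slopes of these lines. It is therefore zero for
$j<\mu_v$. Put $w_v:=v_2-v_1z$ and $h_v:=\lceil\mu_v/Q\rceil-1$. Then
$(X-v_1^Q)^{h_v+1}$ divides $G(X,z,w_v)$, and $(X-v_1^Q)^{h_v}$ divides
$G_X(X,z,w_v)$. Irreducibility gives $G(X,z,w_v)\ne0$, so $h_v<\deg_XG$.

The Sylvester matrix of $G,G_X$ with respect to $X$ thus has corank at least
$h_v$ at $w=w_v$. Its determinant is a nonzero element of $F(z)[w]$ of degree
at most $2d^2/Q$, and it vanishes to order at least $h_v$ at $w_v$. The $w_v$
are distinct, so $\sum_vQh_v\le2d^2$. Since $\mu_v\le Q+Qh_v$, the second
bound follows.
\end{proof}

\begin{proposition}\label{prop:first}
There is an irreducible $S\in\bar k[x,y,z]$ with $\LL(S)=\LL$, of a type
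$(d_S,e_S)$ satisfying
\[
 e_S\lesssim rK^{-3/8},\qquad r\lesssim Q(S)\le d_S\lesssim n/r.
\]
\end{proposition}

\begin{proof}
Put $d:=\lfloor rsK^{-5/8}\rfloor$, $e:=\lfloor2n/d\rfloor$, and
$Q_0:=rK^{-1/2}$. By \eqref{eq:sizes},
\[
 e\lesssim rK^{-3/8},\qquad d^2=o(I),\qquad Q_0d=o(n),\qquad
 d/Q_0\le sK^{-1/8}.
\]
Take a polynomial of type $(d,e)$ given by \eqref{eq:interpolation}. Its
irreducible factors $S_i$ have types $(d_i,e_i)$ with $\sum d_i\le d$ and
$\sum e_i\le e$. Write $Q_i=Q(S_i)$, and assign each line to one set
$\LL(S_i)$ containing it.

By Lemma~\ref{lem:mult}, the lines assigned to factors with $Q_i\le e_i$ or
$Q_i=\infty$ have at most $2me+2d^2+n=o(I)$ incidences. By (E1) there are
$o(n)$ such lines. The factors with $e_i<Q_i\le Q_0$ receive at most
$3Q_0d=o(n)$ lines. Hence the factors with $Q_0<Q_i<\infty$ together vanish at
$\gtrsim sn\gtrsim I$ incidences.

On a line, such a factor is a polynomial in $x^{Q_i}$ of degree at most
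$d_i/Q_0$. At a point, it is a polynomial in $z$ of degree at most $e_i$. Its
zero set in $Z$ is therefore $\theta_i$-rigid with
$\theta_i=e_i/r+d_i/(Q_0s)$, and $\sum\theta_i\lesssim K^{-1/8}$. By
Lemma~\ref{lem:rigid}(a), one of these factors, say $S$, vanishes on all of
$Z$. Since $d/Q_0<s$, we have $\LL(S)=\LL$.

Next take a nonzero $T$ of type $(\lceil8n/r\rceil,\lfloor r/4\rfloor)$ with
$\LL(T)=\LL$. Suppose $S\nmid T$, and let $\lambda,\lambda'$ be
indeterminates. By Gauss's lemma, $S':=T+(\lambda+\lambda'x)S$ is irreducible
over $\bar k(\lambda,\lambda')$. Moreover $Q(S')=1$, because $S$ and $xS$
cannot both be polynomials in $x^p,z,w$. As $(n/r)^2\lesssim I/K$,
Lemma~\ref{lem:mult}(c) gives $I\le m(r/4+1)+o(I)$, contradicting (E2).

Thus $S\mid T$, and we may take $d_S\lesssim n/r$ and $e_S\le e$. Finally,
$n\le d_S(2e_S+Q(S))$ gives $Q(S)\gtrsim r$.
\end{proof}

\section{The multi-affine relation}\label{sec:relation}

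Let $J_1,J_2$ be nonempty sets of nonnegative integers with
$\max J_1<\min J_2$, whose sizes do not depend on the index. Put
$J=J_1\cup J_2$. For each $j\in J$ introduce a \emph{block} of two variables
$u_j=(\xi_j,\eta_j)$. We regard $Z$ as a subset of $(\bar k^2)^J$ by setting
\[
 u_i=(z^{p^i},w^{p^i})\quad(i\in J_1),\qquad
 u_j=(x^{p^j},y^{p^j})\quad(j\in J_2).
\]
The \emph{flat} of a point $(x,y)\in P$ is obtained by fixing the blocks in
$J_2$ and letting each $u_i$, $i\in J_1$, range independently over the line
$\eta_i=y^{p^i}-x^{p^i}\xi_i$. The flat of a line $(z,w)$ is obtained by
fixing the blocks in $J_1$ and letting each $u_j$, $j\in J_2$, range over
$\eta_j=z^{p^j}\xi_j+w^{p^j}$. Each incidence lies on its two flats. At a
given incidence, $\partial_i$ and $\partial_j$ denote differentiation in the
constant directions $(1,-x^{p^i})$ and $(1,z^{p^j})$ of these lines.

For $D=(D_j)_{j\in J}$, let $\Pi(D)$ be the space of polynomials over $\bar k$
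of degree at most $D_j$ in each $u_j$. Call $D$ \emph{admissible} if
$D_jp^j<p^{j'}$ whenever $j<j'$ in $J$, and
\[
 D_ip^i\lesssim rK^{-1/4}\quad(i\in J_1),\qquad
 D_jp^{j-\min J_2}\lesssim sK^{-1/4}\quad(j\in J_2).
\]

\begin{lemma}\label{lem:dichotomy}
If $D$ is admissible, then each $T\in\Pi(D)$ either vanishes on every flat or
vanishes at only $O(K^{-3/20}I)$ incidences.
\end{lemma}

\begin{proof}
On the flat of a line, $T$ is a polynomial in $(\xi_j)_{j\in J_2}$. The
substitution $\xi_j=x^{p^j}$ sends its monomials to distinct monomials, by
uniqueness of base $p$ expansions. The result is a polynomial in
$x^{p^{\min J_2}}$ of degree $O(sK^{-1/4})$. So unless $T$ vanishes on this
flat, it vanishes at $O(sK^{-1/4})$ incidences of the line. The same holds for
points, with $r$ in place of $s$. Now apply (E1) and
Lemma~\ref{lem:rigid}(a).
\end{proof}

A \emph{relation} consists of sets $J_1,J_2$, an integer $M\asymp K^{1/8}$,
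and an irreducible polynomial $\Theta$ of degree $\delta_j\ge1$ in each $u_j$,
with the following properties.
\begin{enumerate}
\item[(R1)] A polynomial in $\Pi(M\delta)$ vanishes on $Z$ if and only if it
is divisible by $\Theta$.
\item[(R2)] $M\delta_jp^j<p^{j'}$ whenever $j<j'$ in $J$.
\item[(R3)] $\delta_ip^i\lesssim rK^{-3/8}$ for $i\in J_1$, and
$r\lesssim p^j\le\delta_jp^j\lesssim n/r$ for $j\in J_2$.
\end{enumerate}
Since $n/r^2\asymp s/K$, conditions (R2) and (R3) make $M\delta$ admissible.
They also give $\max\{M,p\}^{|J|-1}\le I$. By \eqref{eq:hyp}, whatever the
implied constants,
\begin{equation}\label{eq:boundedJ}
 |J|\le1+9/\varepsilon.
\end{equation}

\begin{lemma}\label{lem:exists}
A relation exists.
\end{lemma}

\begin{proof}
Take $S$ from Proposition~\ref{prop:first}, and put $Q=Q(S)$, $J_1=\{0\}$,
$J_2=\{\log_pQ\}$, and $M=\lfloor K^{1/8}\rfloor$. For a polynomial $T$ in two
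blocks, write $T^*:=T(z,w;x^Q,y^Q)$, with $w=y-zx$.

Suppose $U\in\bar k[x^Q,z,w]$ has type $(d,e)$. Using $w^Q=y^Q-z^Qx^Q$, write
$U=\sum_{i<Q}w^iU_i(z,x^Q,y^Q)$. The monomials $x^iy^{i'}$ with $i,i'<Q$ form
a basis of $\bar k[x,y,z]$ over $\bar k[z,x^Q,y^Q]$, and the coefficient of
$x^i$ in $U$ is $(-z)^iU_i$. Hence $U=T^*$ for a unique $T$ with $\deg_wT<Q$,
and this $T$ lies in $\Pi(e,d/Q)$.

Define $\Theta$ in this way by $\Theta^*=S$. It is irreducible by uniqueness.
It involves both blocks, because $Q<\infty$ and $S$ is not a $Q$th power.
Conditions (R2) and (R3) follow from Proposition~\ref{prop:first}.

Let $T\in\Pi(M\delta)$ vanish on $Z$. Then $T^*$ has type $(2Md_S,Me_S)$, and
$\LL(T^*)=\LL$ by Lemma~\ref{lem:dichotomy}. As $3Md_Se_S=o(n)$,
Lemma~\ref{lem:mult}(a) gives $S\mid T^*$. The quotient lies in
$\bar k[x^Q,z,w]$, so it equals $T_1^*$ with $\deg_wT_1\le Me_S$. Since
$(M+1)e_S<Q$, uniqueness gives $T=\Theta T_1$.
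\end{proof}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:transverse}
Let $\pp$ be a prime ideal of height two in $\bar k[u_j:j\in J]$. Suppose that
$f,g\in\pp\cap\Pi(D)$, that $f$ is irreducible with $df\ne0$ modulo $\pp$, and
that $f\nmid g$. Then there is $g'\in\pp\cap\Pi(2D)$ such that $df$ and $dg'$
are linearly independent modulo $\pp$.
\end{lemma}

Let $\gamma_j$ be the vector whose $j$th block is
$(\Theta_{\eta_j},-\Theta_{\xi_j})$ and whose other blocks are zero. Let $Y$
be the hypersurface $\Theta=0$, with function field $\kappa$ and generic point
$\hat u$.

\begin{lemma}\label{lem:ruled}
There is a relation such that, for every $j\in J$, we have
$\Theta_{\eta_j}\ne0$ and $\Theta(\hat u+t\gamma_j(\hat u))=0$ in $\kappa[t]$.
\end{lemma}

\begin{proof}
By \eqref{eq:boundedJ} we may choose a relation, along a subsequence, with
$|J|$ as large as possible. Suppose $\Theta$ depends on $u_j$ only through
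$u_j^p:=(\xi_j^p,\eta_j^p)$. Then we use $u_j^p$ as a block with index $j+1$
in place of $u_j$. This does not change $\delta_jp^j$. It preserves (R1),
since a polynomial quotient of polynomials in $u_j^p$ is again a polynomial in
$u_j^p$. Repeating, we may assume that every $\gamma_j$ is nonzero.

Since $\Theta$ vanishes on the flats, $\partial_j\Theta=0$ at each incidence.
If $\Theta_{\eta_j}$ were zero, then $\Theta_{\xi_j}$ would vanish on $Z$, and
would be zero by (R1). Hence $\Theta_{\eta_j}\ne0$. Suppose that the second
assertion fails for some $j$, along a subsequence. We will construct a
relation with one more block.

\smallskip\noindent\emph{The order of contact.}
At an incidence, $\gamma_j$ points along a flat. So the coefficient of $t^h$
in $\Theta(u+t\gamma_j(u))$ vanishes on $Z$. It lies in $\Pi((h+1)\delta)$,
and is therefore divisible by $\Theta$ for $h<M$. The order $R$ of
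$\Theta(\hat u+t\gamma_j(\hat u))$ at $t=0$ thus satisfies
$M\le R\le\delta_j$.

Keep the other blocks fixed, put $\xi_j=\hat\xi_j+t$, and solve $\Theta=0$ for
$\eta_j$. The solution is
\begin{equation}\label{eq:arc}
 \eta(t)=\hat\eta_j+\alpha t+ct^R+\cdots\in\kappa[[t]],\qquad c\ne0.
\end{equation}
Its coefficients are the Hasse derivatives $\mathsf D^h\hat\eta_j$ with
respect to $\xi_j$. The identity
$\mathsf D^h\mathsf D^{R-h}=\binom Rh\mathsf D^R$ shows that $p\mid\binom Rh$
for $1\le h\le R-2$, and hence for $0<h<R$. Therefore $R$ is a power of $p$.

Add the index $j':=j+\log_pR$ to the part of $J$ containing $j$. By (R2), it
precedes the next element of $J$. Put
\[
 D_j=R-1,\qquad D_{j'}=\lfloor M\delta_j/R\rfloor-1,\qquad
 D_h=M\delta_h\quad(h\ne j,j').
\]
Then $D$ is admissible. The substitution $u_{j'}=u_j^R$ defines an injection
$T\mapsto T^\flat$ from $\Pi(D)$ to $\Pi(M\delta)$ which preserves values on
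$Z$.

\smallskip\noindent\emph{Differentials of the new equations.}
Let $\tilde u(t)$ have blocks $\hat u_j+t(1,\alpha)$ at $j$, $\hat u_j^R$ at
$j'$, and $\hat u_h$ elsewhere. The polynomials vanishing at $\tilde u(t)$
form a prime ideal $\pp$. It has height two, since we added two variables and
one transcendental $t$.

Suppose $T\in\Pi(D)$ vanishes on $Z$. By (R1), $T^\flat$ vanishes along the
arc \eqref{eq:arc}. Expanding gives
\[
 T(\tilde u(t))+t^R\bigl(cT_{\eta_j}+T_{\xi_{j'}}+\alpha^RT_{\eta_{j'}}\bigr)
 (\tilde u(0))\equiv0\pmod{t^{R+1}}.
\]
The first term has degree less than $R$ in $t$. Hence $T\in\pp$ and
\begin{equation}\label{eq:gradient}
 cT_{\eta_j}+T_{\xi_{j'}}+\alpha^RT_{\eta_{j'}}=0\quad\text{at }\tilde u(0).
\end{equation}
Conversely, $T(\tilde u(0))=0$ implies $\Theta\mid T^\flat$. So for
$T\in\Pi(D)$, vanishing on $Z$, vanishing at $\tilde u(0)$, and membership in
$\pp$ are equivalent.

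We claim that if $T,T'\in\pp\cap\Pi(D/2)$, then $dT,dT'$ are dependent modulo
$\pp$. At each incidence $\partial_{j'}T=\partial_{j'}T'=0$, by
Lemma~\ref{lem:dichotomy}. Thus
$T_{\xi_{j'}}T'_{\eta_{j'}}-T_{\eta_{j'}}T'_{\xi_{j'}}$ vanishes on $Z$, and
hence at $\tilde u(0)$. Some nontrivial linear combination of $dT,dT'$ at
$\tilde u(0)$ therefore has zero $j'$th block. Its $\eta_j$-component is zero
by \eqref{eq:gradient}. Since $d(u_j^R)=0$, its components in the old blocks
are those of the same combination of $dT^\flat,dT'^\flat$, which is a multiple
of $d\Theta(\hat u)$. As $\Theta_{\eta_j}(\hat u)\ne0$, the combination is
zero. All $2\times2$ minors of $(dT,dT')$ thus vanish at $\tilde u(0)$. They
belong to $\Pi(D)$, so they lie in $\pp$, proving the claim.

\smallskip\noindent\emph{The new relation.}
By (R1), evaluation on $Z$ has rank
$\dim\Pi(M\delta)-\dim\Pi((M-1)\delta)\lesssim M^{-1}\dim\Pi(M\delta)$ on
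$\Pi(M\delta)$. Put $D'=\lfloor D/4\rfloor$. Since
$\dim\Pi(D')\gtrsim\dim\Pi(M\delta)$, we obtain
\begin{equation}\label{eq:codim}
 \dim(\pp\cap\Pi(D'))\ge(1-O(1/M))\dim\Pi(D').
\end{equation}
Let $\Theta'$ be a nonzero element of $\pp\cap\Pi(D')$ of least total degree,
with block degrees $\delta'_h$. It is irreducible. In particular it is not a
$p$th power, so minimality gives $d\Theta'\ne0$ modulo $\pp$. The claim and
Lemma~\ref{lem:transverse} now show that
$\pp\cap\Pi(D')=\Theta'\,\Pi(D'-\delta')$. For each $h$ this space has
dimension at most $(1-\delta'_h/(D'_h+2))\dim\Pi(D')$. Comparison with
\eqref{eq:codim} gives
\begin{equation}\label{eq:newdegrees}
 \delta'_h\lesssim D_h/M.
\end{equation}

It remains to check that $\Theta'$ involves every block. For $h\ne j,j'$ this
follows from $\Theta\mid\Theta'^\flat$. So does $\delta'_{j'}\ge1$, since
$D_j<\delta_j$. If $\delta'_j=0$, then $\Theta'^\flat$ depends on $u_j$ only
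through $u_j^R$, and so vanishes at $\hat u$ to order at least $R$ in the
$\eta_j$-direction. This forces $\Theta^R\mid\Theta'^\flat$, which contradicts
\eqref{eq:newdegrees} for any $h\ne j,j'$.

Choose an integer $M'\asymp M$ with $M'\delta'\le D'$. Then $\Theta'$ and $M'$
satisfy (R1). They satisfy (R2) because $D$ is admissible, and (R3) by
\eqref{eq:newdegrees} and $R\le\delta_j$. This contradicts the maximality of
$|J|$.
\end{proof}

\begin{proposition}\label{prop:affine}
For the relation of Lemma~\ref{lem:ruled}, every $\delta_j$ equals $1$, and
$\Theta$ may be taken to have coefficients in $k$. There is a connected
bipartite graph with parts $J_1,J_2$ such that, at all but $o(I)$ incidences,
\begin{equation}\label{eq:nonzero}
 \Theta_{\eta_j}\ne0\ \text{ for all }j\in J,\qquad
 \partial_i\partial_j\Theta\ne0\ \text{ for all edges }ij.
\end{equation}
\end{proposition}

\begin{proof}
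For nonempty $U\subseteq J$, let $k_U\subset\bar\kappa$ be the algebraic
closure of $\bar k(\hat u_h:h\notin U)$. We abbreviate $k_{\{i\}}$ and
$k_{\{i,j\}}$ to $k_i$ and $k_{ij}$. Any $|J|-1$ blocks of $\hat u$ are
algebraically independent. The locus of $\hat u_U$ over $k_U$ is therefore a
hypersurface, whose irreducible equation $\Theta_U$ involves every block in
$U$.

Let $E_j$ be the line in the $j$th plane through $\hat u_j$ with direction
$\gamma_j(\hat u)$. We identify it with its slope and intercept, which lie in
$\kappa$. It is a component of the curve obtained from $\Theta=0$ by fixing
the other blocks, so it is defined over $k_j$. Call distinct $i,j$
\emph{linked} if $\Theta$ does not vanish on $E_i\times E_j$, the remaining
blocks being those of $\hat u$.

\smallskip\noindent\emph{Pairs of blocks.}
If $i,j$ are not linked, then $E_j$ is defined over $k_i$. Indeed, the points
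$u_j$ such that $\Theta$ vanishes on $E_i\times\{u_j\}$ form a proper closed
subset of the plane which is defined over $k_i$ and contains $E_j$.

Suppose that $i,j$ are linked, and put $F=k_{ij}$. We claim that
\begin{equation}\label{eq:linked}
 k_i\cap k_j=F,\qquad E_i\text{ is defined over }F(\hat u_j).
\end{equation}
Suppose $\tau\in(k_i\cap k_j)\setminus F$. Over $\overline{F(\tau)}$, each of
$\hat u_i,\hat u_j$ has transcendence degree one, and the pair has
transcendence degree two. Its locus is thus a product of irreducible curves on
which $\Theta$ vanishes. Since $\Theta_{\eta_i}$ and $\Theta_{\eta_j}$ are
nonzero at $\hat u$, these curves are $E_i$ and $E_j$. This contradiction
proves the first assertion.

If $\trdeg F(E_j)/F\le1$, then $E_j$ is algebraic over $F(\hat u_j)$, because
$\hat u_j$ lies on $E_j$ and has transcendence degree two over $F$. Then $E_j$
is defined over $k_i\cap k_j=F$, which is impossible for the same reason. So
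$E_j$ is a generic line over $F$, and $k_j=\overline{F(E_j)}$.

The extension $F(\hat u_j,E_i)/F(\hat u_j)$ is finite. It is separable since
$\Theta_{\eta_i}(\hat u)\ne0$. It therefore defines an irreducible finite
\'etale cover of an open subset of the plane. Bertini's theorem
\cite[Th\'eor\`eme~6.3]{Jou} states that, under a dominant morphism from an
irreducible variety to the plane, the preimage of the generic line is
geometrically irreducible. But the inclusion
$F(\hat u_j,E_i)\subset k_j(\hat u_j)$ gives a rational section of our cover
over $E_j$. Hence the cover has degree one, proving \eqref{eq:linked}.

\smallskip\noindent\emph{The graph of linked pairs is connected.}
First, $\bigcap_{i\in U}k_i=k_U$ for every connected $U$. Indeed, if
$h\notin U$ is linked to $j\in U$, then
$k_U\cap k_h=k_U\cap k_{jh}=k_{U\cup\{h\}}$. The first equality uses
\eqref{eq:linked}, and the second uses the independence of the blocks other
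than $j$.

Suppose $U\ne J$ is a connected component. By the preceding two paragraphs and
the statement on unlinked pairs, $E_j$ is defined over $k_U$ for every
$j\notin U$. Call $u\in Y$ \emph{regular} if every $\Theta_{\eta_j}(u)$ is
nonzero. For such $u$, let $H(u)$ be the unique component through $u_U$ of the
hypersurface $\Theta(\,\cdot\,,u_{J\setminus U})=0$. Then
\begin{equation}\label{eq:product}
 H(u)\times\{u_{J\setminus U}+t\gamma_j(u)\}\subseteq Y
 \qquad\text{for all }t\text{ and all }j\notin U.
\end{equation}
For $u=\hat u$ this holds because $\hat u_U$ is a generic point of $H(\hat u)$
over $k_U$ and $E_j$ is defined over $k_U$. In general, parametrize $H(u)$
formally at $u_U$ by solving for one variable $\eta_i$, $i\in U$. This
expresses \eqref{eq:product} as the vanishing of a power series whose
coefficients are polynomials in $u$ and $1/\Theta_{\eta_i}(u)$. These vanish
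at $\hat u$, and hence at every regular point.

Consequently $H(u')=H(u)$ whenever $u$ and $u'=u+t\gamma_j(u)$ are regular.
For $j\notin U$ this follows from \eqref{eq:product}. For $j\in U$ it holds
because the line joining $u_U$ and $u'_U$ lies in $H(u)$. Two regular points
of a flat can both be joined to a sufficiently general point of that flat by
such moves, changing one block at a time. So $H$ is constant on the regular
points of each flat.

By Lemma~\ref{lem:dichotomy} and (R1), only $O(K^{-3/20}I)$ incidences are not
regular. Lemma~\ref{lem:rigid}(b) shows that $H$ takes one value on
$\gtrsim I$ incidences. The equation of this hypersurface belongs to
$\Pi(\delta)$, so it vanishes on $Z$ by Lemma~\ref{lem:dichotomy}. It is then
divisible by $\Theta$, although it involves only the blocks in $U$. This
contradiction proves connectedness.

\smallskip\noindent\emph{The degrees.}
The polynomial $\Theta_U$ has degree one in $u_j$ exactly when $E_j$ is
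defined over $k_U(\hat u_{U\setminus\{j\}})$. By \eqref{eq:linked},
$\Theta_{\{i,j\}}$ has degrees $(1,1)$ for linked $i,j$. If also $i,j\in U$,
then fixing the other blocks turns $\Theta_U$ into a product of conjugates of
$\Theta_{\{i,j\}}$, up to a scalar. So for connected $U$, all block degrees of
$\Theta_U$ are equal.

We show by induction that they equal one. This holds for singletons. Let
$h\notin U$ be linked to $j\in U$, and put $F=k_{U\cup\{h\}}$, $v=\hat u_h$,
and $v'=\hat u_{U\setminus\{j\}}$. By induction and \eqref{eq:linked}, $E_j$
is defined over
\[
 \overline{F(v)}(v')\cap\overline{F(v')}(v)=F(v,v').
\]
The equality holds because $\overline{F(v)}$ and $\overline{F(v')}$ are
linearly disjoint over $F$. This completes the induction, and $U=J$ gives
$\delta_j=1$ for all $j$. By (R1), $\Theta$ now spans the solution space of a
linear system over $k$, so we may take its coefficients in $k$.

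Finally, $\Theta(u+t\gamma_i+t'\gamma_j)=\Theta(u)+tt'N_{ij}(u)$ with
$N_{ij}\in\Pi(3\delta)$, and $i,j$ are linked exactly when
$\Theta\nmid N_{ij}$. At an incidence,
$N_{ij}=\Theta_{\eta_i}\Theta_{\eta_j}\partial_i\partial_j\Theta$. This
vanishes if $i,j$ belong to the same part of $J$, so the graph is bipartite by
(R1). Lemma~\ref{lem:dichotomy} and (R1) give \eqref{eq:nonzero}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The relation now has bounded degree and boundedly many variables, so we can
pass to a limit. Fix a nonprincipal ultrafilter $\omega$ on the indices. From
now on, limits and asymptotic notation are taken along $\omega$. On the
disjoint union of the sets $Z$, choose an ultrafilter $\mathcal U$ containing
every set whose density in $Z$ tends to $1$. Every member of $\mathcal U$ then
has positive limiting density.

Let $\KK$ be the field of functions assigning to each incidence an element of
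the corresponding field $k$, modulo $\mathcal U$. Let $\KK_0$ be the subfield
of functions depending only on the index. Let $\KK_P$ and $\KK_\LL$ consist of
those depending only on the index and the point, respectively the index and
the line. These fields are perfect, with $x,y\in\KK_P$ and $z,w\in\KK_\LL$.
The ultrapower $\Z^*$ of $\Z$ along $\omega$ acts on all four fields by
automorphisms $c\mapsto c_t:=c^{p^t}$. For $T\subseteq\Z^*$, write
$c_T=(c_t)_{t\in T}$.

The set $J$ becomes a finite subset of $\Z^*$, and $\Theta$ becomes a
polynomial over $\KK_0$. It vanishes on the two flats of $(x,y,z,w)$, and
\eqref{eq:nonzero} holds in $\KK$. After applying an automorphism we may
assume $\min J=0$. Put $j^*=\max J$. By (R3) and (E2),
\begin{equation}\label{eq:width}
 p^{j^*}\lesssim n/r\le I/(rs)=rs/K.
\end{equation}

Let $O$ be the group of $t\in\Z^*$ for which $p^{|t|}$ is bounded. Either $p$
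is constant along $\omega$ and $O=\Z$, or $p\to\infty$ and $O=0$. A bar
denotes the image in the ordered group $\Z^*/O$. By (R2), the elements of $J$
have distinct images. Let $G$ be the group generated by $J$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We establish \eqref{eq:goal} in four steps.

\smallskip\noindent\emph{Step 1. Transcendence degrees.}
Let $t_1<\dots<t_h$ be distinct modulo $O$. Then
\begin{equation}\label{eq:independent}
 p^{t_h-t_1}=o(r)\ \Longrightarrow\
 z_{t_1},\dots,z_{t_h}\text{ are algebraically independent over }\KK_P.
\end{equation}
Indeed, a nonzero relation would give, at each point of $P$ where its
coefficients are not all zero, a nonzero polynomial in $z^{p^{t_1}}$ of degree
$o(r)$. It would hold at only $m\cdot o(r)=o(I)$ incidences at these points,
and these do not form a member of $\mathcal U$. The same statement holds with
$x,s,\KK_\LL$ in place of $z,r,\KK_P$.

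By (R3), $z_{J_1}$ is independent over $\KK_P$, and $x_{J_2}$ is independent
over $\KK_\LL$. For $i\in J_1$ and $j\in J_2$, vanishing on the flats gives
$\Theta_{\xi_j}+z_j\Theta_{\eta_j}=0$ and
$\Theta_{\xi_i}-x_i\Theta_{\eta_i}=0$. Since $y_t=z_tx_t+w_t$, it follows that
$\KK_P(z_J)=\KK_P(z_{J_1})$ and $\KK_\LL(x_J)=\KK_\LL(x_{J_2})$.

Let $\Omega^z$ and $\Omega^x$ be the spaces of K\"ahler differentials of these
fields over $\KK_P$ and $\KK_\LL$ respectively. They have bases $dz_{J_1}$ and
$dx_{J_2}$. Differentiating the two equations gives
\[
 \Theta_{\eta_j}\,dz_j=-\sum_{i\in J_1}(\partial_i\partial_j\Theta)\,dz_i,
 \qquad
 \Theta_{\eta_i}\,dx_i=\sum_{j\in J_2}(\partial_i\partial_j\Theta)\,dx_j.
\]
If $U$ is a nonempty proper subset of $J$, some edge $ij$ of the graph has
exactly one endpoint in $U$. Then either $j\in U$ and $dz_j$ is outside the
span of $dz_{U\cap J_1}$, or $i\in U$ and $dx_i$ is outside the span of
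$dx_{U\cap J_2}$. Thus
\begin{equation}\label{eq:ranks}
 \dim\Omega^z+\dim\Omega^x=|J|,\qquad\rank dz_U+\rank dx_U\ge|U|+1.
\end{equation}

\smallskip\noindent\emph{Step 2. The group $\bar G$ is cyclic.}
For finite $T\subset\bar G$, choose any representatives and put
\[
 \rho(T):=\trdeg\KK_P(z_T)/\KK_P+\trdeg\KK_\LL(x_T)/\KK_\LL,\qquad
 \psi(T):=\rho(T)-|T|.
\]
The function $\psi$ is submodular and translation invariant. Over a perfect
field, the rank of the differentials of a finite family is at most its
transcendence degree. So Step~1 gives $\psi(\bar J)=0$, and $\psi(U)\ge1$ for
every nonempty proper $U\subset\bar J$.

Join $t,t'\in T$ if $\bar J+t$ meets $\bar J+t'$, and let $c(T)$ be the number
of connected components. We claim that
\begin{equation}\label{eq:kneser}
 \rho(\bar J+T)\le|\bar J+T|-|T|+c(T).
\end{equation}
By subadditivity, it suffices to prove $\psi(\bar J+T)\le1-|T|$ for connected
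$T$. We use induction on $|T|$. Remove the largest element $t$, leaving
components $T_1,\dots,T_h$. The sets $\bar J+T_i$ are disjoint. Each meets
$\bar J+t$ in a nonempty set which omits its largest element. Adding these
sets to $\bar J+t$ one at a time, submodularity gives
\[
 \psi(\bar J+T)\le\sum_i\bigl(\psi(\bar J+T_i)-1\bigr)
 \le-\sum_i|T_i|=1-|T|.
\]

If $p\ge I^\varepsilon$, then $j^*\le1/\varepsilon$, so $G\subseteq\Z$ is
cyclic. Otherwise $K\ge I^\varepsilon$. In this case define
\[
 \pi(t):=\lim\frac{\log p^t}{\log I},\qquad
 \lambda_r:=\lim\frac{\log r}{\log I},\qquad
 \lambda_s:=\lim\frac{\log s}{\log I}.
\]
Then $\pi$ is a homomorphism on $\bar G$ with $0<\pi(j^*)\le1$. We have
$\lambda_r,\lambda_s\le1$, and \eqref{eq:width} gives
\begin{equation}\label{eq:gap}
 \pi(j^*)\le\lambda_r+\lambda_s-\varepsilon.
\end{equation}
The group $\bar G$ is finitely generated and torsion-free. Suppose
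$\bar G=\Z^h$ with $h\ge2$, and choose coordinates so that
$\pi_1:=\pi(1,0,\dots,0)>0$. For a large integer $N$ and a real interval
$\Delta$, put
\[
 B(\Delta):=\{t\in\Z^h:\pi(t)\in\Delta,\ 1\le t_2,\dots,t_h\le N\}.
\]
Take $T=B([\theta,\theta+2))$ with $0\le\theta<\pi_1$.

Choose $j\in\bar J$ linearly independent of $\bar j^*$. Starting from any
$t\in T$, repeatedly add $j$ if $\pi(t)<\theta+1$, and subtract $\bar j^*$
otherwise. This walk keeps $\pi(t)$ in $[\theta,\theta+2)$ and never repeats,
so it eventually violates one of the conditions $1\le t_i\le N$. Every
component of $T$ therefore comes within bounded distance of that boundary, and
$c(T)=O(N^{h-2})$. Similarly, all but $O(N^{h-2})$ elements of $\bar J+T$ lie
in $B([\theta,\theta+2+\pi(j^*)))$. By \eqref{eq:independent} and
\eqref{eq:kneser},
\[
 |B([\theta,\theta+\lambda_r))|+|B([\theta,\theta+\lambda_s))|
 \le|B([\theta+2,\theta+2+\pi(j^*)))|+O(N^{h-2}).
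\]
The mean of $|B(\theta+\Delta)|$ over $\theta\in[0,\pi_1)$ is
$|\Delta|N^{h-1}/\pi_1$. Averaging and letting $N\to\infty$ gives
$\lambda_r+\lambda_s\le\pi(j^*)$, contrary to \eqref{eq:gap}.

Thus in all cases $\bar G=\Z\bar g$, with $g\in G$ and $\bar g>0$. Write
$\bar j^*=\beta\bar g$, and put
\[
 a:=\trdeg\KK_P(z_G)/\KK_P,\qquad b:=\trdeg\KK_\LL(x_G)/\KK_\LL.
\]
An interval $T\subset\bar G$ with at least $2\beta$ elements is connected.
Indeed, the steps $\pm\bar j^*$ connect each residue class modulo $\beta$, and
the steps in $\bar J$ connect the classes. So \eqref{eq:kneser} gives
$a+b\le\beta+1$. By \eqref{eq:independent}, we have $a,b\ge1$,
$r\lesssim p^{ag}$, and $s\lesssim p^{bg}$. Now \eqref{eq:width} gives
$p^{(a+b-\beta)g}\gtrsim K\to\infty$. Hence
\begin{equation}\label{eq:critical}
 a+b=\beta+1.
\end{equation}

\smallskip\noindent\emph{Step 3. The group $G$ equals $\Z g$.}
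We must show $G\cap O=0$, so assume $O=\Z$. Then $\KK$ has characteristic $p$.
Put $\Gamma:=G+\Z=\Z g\oplus\Z$.

Any $a$ consecutive terms of $(z_{ig})_{i\in\Z}$ form a transcendence basis of
$\KK_P(z_\Gamma)$ over $\KK_P$. To see this, take the shortest dependent run.
Its relation involves both end terms, so by translation every term is
algebraic over a run that is shorter by one. The same holds for $b$
consecutive terms of $(x_{ig})$.

Fix a transcendence basis $z_{B_0}$. For any other transcendence basis $z_B$
with $B\subset\Gamma$, put
\[
 \iota^z(B):=\log_p[\mathcal F:\KK_P(z_B)]_{\rm insep}
 -\log_p[\mathcal F:\KK_P(z_{B_0})]_{\rm insep}.
\]
Here $\mathcal F\subset\KK_P(z_\Gamma)$ is any finitely generated extension
containing both bases. The choice does not matter, because inseparable degrees
are multiplicative. Put $\iota^z(B)=\infty$ if $z_B$ is not a transcendence
basis, and define $\iota^x$ in the same way. For a multiset $X$ of $\beta+1$
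elements of $\Gamma$, let
\[
 \val(X):=\min_{X=B\sqcup B'}\bigl(\iota^z(B)+\iota^x(B')\bigr).
\]
This function has three properties.
\begin{enumerate}
\item[(i)] Adding $1$ to one element of $X$ adds $1$ to $\val(X)$.
\item[(ii)] $\val(X+g)=\val(X)+\chi$ for an integer $\chi$ independent of
$X$.
\item[(iii)] For fixed $X'$, the value $\val(X'\sqcup(J\setminus\{j\}))$ is
the same for all $j\in J$.
\end{enumerate}
Property (i) follows from $c_{t+1}=c_t^p$. Property (ii) holds because
translation is a field automorphism.

For (iii), suppose that the value is finite for some $j$. Write an optimal
splitting as $B=B_1\sqcup C$, $B'=B_1'\sqcup C'$, where
$C\sqcup C'=J\setminus\{j\}$. Let $F$ and $F'$ be the perfect closures of
$\KK_P(z_{B_1})$ and $\KK_\LL(x_{B_1'})$. The spaces $\Omega_{F(z_J)/F}$ and
$\Omega_{F'(x_J)/F'}$ have dimensions $|C|$ and $|C'|$. After extension of
scalars they are quotients of $\Omega^z$ and $\Omega^x$, and the total
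dimension has dropped by one. By \eqref{eq:ranks}, in these quotients
\[
 \rank dz_U+\rank dx_U\ge|U|\qquad\text{for every }U\subsetneq J.
\]
The matroid partition theorem \cite{EF} states that a set splits into an
independent set of each of two matroids if the two ranks of every subset $U$
sum to at least $|U|$. So for any $j'\in J$, we can split $J\setminus\{j'\}$
as $\tilde C\sqcup\tilde C'$ with $dz_{\tilde C}$ and $dx_{\tilde C'}$
independent. By counting, both are bases.

Thus $z_{\tilde C}$ is a separating transcendence basis of $F(z_J)/F$. For
large $N$, the field $\mathcal F=\KK_P(z_{B_1-N},z_J)$ is then separable over
$\KK_P(z_{B_1-N},z_{\tilde C})$. Hence
\[
 [\mathcal F:\KK_P(z_{B_1},z_{\tilde C})]_{\rm insep}=p^{N|B_1|}
 \le[\mathcal F:\KK_P(z_{B_1},z_C)]_{\rm insep}.
\]
The same holds for $x$. So the value for $j'$ is at most the value for $j$,
and (iii) follows by symmetry.

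Let $X_0\supseteq J$ be a set of representatives in $\Gamma$ of
$0,\bar g,\dots,\beta\bar g$. By \eqref{eq:critical}, $\val(X_0)$ is finite.
By (iii), the function
\[
 f(t):=\val\bigl((X_0\setminus\{j\})\sqcup\{t\}\bigr)-\val(X_0)
\]
does not depend on $j\in J$. Taking $t=j$ shows that $f$ vanishes on $J$. By
(i), $f(t+1)=f(t)+1$. The sets $(X_0\setminus\{j^*\})+g$ and
$X_0\setminus\{0\}$ agree modulo $\Z$, so (i) and (ii) give
$f(t+g)=f(t)+\chi'$ for a constant $\chi'$. Therefore $f:\Gamma\to\Z$ is a
homomorphism which vanishes on $G$ and is the identity on $\Z$. This proves
$G\cap\Z=0$.

\smallskip\noindent\emph{Step 4. Finding the subfield.}
We first show that $\mathcal E:=\KK_0(x_G,y_G)$ is finitely generated over
$\KK_0$. The vanishing of $\Theta$ on the flat of $(x,y)$ is a polynomial
identity in $(\xi_i)_{i\in J_1}$. Fix $h\in J$. Since $\Theta$ is
multi-affine, this identity is a linear system for $(x_h,y_h)$ over
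$\KK_0(x_j,y_j:j\in J\setminus\{h\})$. A solution $(\dot x,\dot y)$ of the
homogeneous system satisfies, identically on the flat,
\[
 (\dot y-\dot x\xi_h)\Theta_{\eta_h}=0\quad\text{if }h\in J_1,\qquad
 \dot x\Theta_{\xi_h}+\dot y\Theta_{\eta_h}=0\quad\text{if }h\in J_2.
\]
In the first case $\dot x=\dot y=0$ by \eqref{eq:nonzero}. In the second case,
evaluating at the incidence gives $\dot y=z_h\dot x$. Applying $\partial_i$
for a neighbor $i$ of $h$ then gives $\dot x\,\partial_i\partial_h\Theta=0$,
so again the solution is zero. Hence $(x_h,y_h)$ is rational over the other
pairs. Taking $h=0$ and $h=j^*$ and translating, we see that $\mathcal E$ is
generated by the pairs $(x_{ig},y_{ig})$ with $0\le i\le\beta$.

The space $V:=\KK_P\otimes_{\mathcal E}\Omega_{\mathcal E/\KK_0}$ is therefore
finite-dimensional. The automorphism $\sigma(c)=c_g$ acts bijectively and
semilinearly on $V$ and on $\KK\otimes V$. It preserves the subspace
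\[
 \mathcal N:=\operatorname{span}_\KK\{dy_t-z_t\,dx_t:t\in G\}.
\]
We claim that $dx\notin\mathcal N$. The field $\KK_\LL(x_G)=\KK_\LL\mathcal E$
is finitely generated over $\KK_\LL$, with transcendence degree $b\ge1$. Its
space of differentials over $\KK_\LL$ is thus nonzero. It is spanned by the
translates of $dx$ under powers of $\sigma$, so $dx\ne0$ there. Every
$dy_t-z_t\,dx_t$ maps to zero in that space, which proves the claim.

Fix a basis of $V$, and let $\zeta$ be a Pl\"ucker vector of $\mathcal N$ with
coordinates in $\KK_P(z_G)$. Then $[\zeta]$ lies on a projective variety
$\mathcal X$ over $\KK_P$ of dimension at most $a$. Moreover $A\sigma(\zeta)$
is proportional to $\zeta$, where $A$ is an invertible matrix over $\KK_P$.

By \L o\'s's theorem, these statements hold over the original fields $k$ on a
set of incidences belonging to $\mathcal U$, as do the statements
$dy-z\,dx\in\mathcal N$ and $dx\notin\mathcal N$. Here $\sigma(c)=c^{p^g}$,
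and the degree and ambient dimension of $\mathcal X$ are bounded. The data
$A,\mathcal X,dx,dy$ depend only on the point. Some point belongs to
$\gtrsim I/m\ge r$ of these incidences. At that point $\mathcal N$ determines
the slope $z$, so we obtain $\gtrsim r$ distinct classes $[\zeta]$.

Let $\F_q:=\{c\in k:c^{p^g}=c\}$. Among our vectors $\zeta$, choose a maximal
linearly independent family $\zeta_1,\dots,\zeta_h$, and write
$A\sigma(\zeta_i)=c_i\zeta_i$ with $c_i\ne0$. Any of the vectors can be
rescaled to the form $\sum\lambda_i\zeta_i$ with first nonzero coefficient
$\lambda_{i_0}=1$. Proportionality then gives
\[
 c_i\lambda_i^{p^g}=c_{i_0}\lambda_i\qquad(1\le i\le h).
\]
The ratio of two nonzero solutions in $k$ belongs to $\F_q$. So, given $i_0$,
each $\lambda_i$ has at most $q$ possible values.

A variety of bounded degree and dimension at most $a$ has $O(q^a)$ points in a
product of sets of size at most $q$. This follows from B\'ezout's theorem by
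induction on the dimension, slicing each component along a nonconstant
coordinate. Applying this to $\mathcal X$ for each $i_0$ gives
$r\lesssim q^a$.

Everything used in this step is symmetric under the duality
\eqref{eq:duality}, so also $s\lesssim q^b$. Finally, \eqref{eq:critical} and
\eqref{eq:width} give
\[
 q^{a+b-1}\le p^{\beta g}=p^{j^*}\lesssim I/(rs).
\]
This is \eqref{eq:goal}, and the theorem follows.
\end{proof}

\section{Examples}\label{sec:examples}

The constructions below are versions of the usual grid and subplane examples;
compare \cite{Lew,Yu}.

\begin{proposition}\label{prop:sharp}
Let $k$ have characteristic $p>0$, and suppose that $m^{1/2}\le n\le m^2$ and
$m,n\le|k|^2$. There are $m$ points and $n$ lines in $k^2$ with
\[
 I(P,\LL)\gtrsim(mn)^{2/3}+m+n+\Phi_k(m,n).
\]
\end{proposition}

\begin{proof}
In this range $m+n\le2(mn)^{2/3}$. It suffices to attain each of the other two
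terms with at most $m$ points and $n$ lines. If $k$ is finite, any $m$ points
and $n$ random nonvertical lines have $mn/|k|$ incidences on average.

\smallskip\noindent\emph{The subfield term.}
Fix $q,a,b$, and put $\beta=a+b-1$, $\mu=m/q^{b+\beta}$, $\nu=n/q^{a+\beta}$,
and $h=\max\{1,\lfloor\min(\mu,\nu)\rfloor\}$. The minimum in \eqref{eq:Phi}
equals
\[
 q^{a+b+\beta}\min\{\mu,\nu,\mu\nu\}\le mn/(hq^\beta).
\]
If $hq^\beta\ge|k|$, the random example suffices. Otherwise choose $t\in k$
with $1,t,\dots,t^{\beta-1}$ independent over $\F_q$. Define $V_j$ as in
Section~\ref{sec:warmup}, and let $B$ be a union of $h$ cosets of $V_\beta$.
The points $V_b\times B$ and the lines with $(z,w)\in V_a\times B$ have
$hq^{a+b+\beta}$ incidences. If $\mu,\nu\ge1$, this is the required example.
Otherwise $h=1$, and random subsets of the permitted sizes retain on average
the proportion $\min(1,\mu)\min(1,\nu)=\min\{\mu,\nu,\mu\nu\}$ of the
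incidences.

\smallskip\noindent\emph{The main term.}
By the random example we may assume $(mn)^{1/3}<|k|$. Call an integer
\emph{round} if it has the form $cp^i$ with $1\le c<p$. Let $r$ and $s$ be the
largest round integers not exceeding $(n^2/m)^{1/3}$ and $(m^2/n)^{1/3}$. Let
$h$ be the least round integer with $h\ge rs$, so that $h\le\min\{2rs,|k|\}$.

Choose $t\in k$ with $|\F_p(t)|\ge h$. For $j\le h$, let $[j]$ be the set of
elements $\sum c_it^i$, where $\sum c_ip^i$ runs over the base $p$ expansions
of $0,\dots,j-1$. Inspecting the leading digit gives $[r][s]\subseteq[h]$ and
$|[h]+[h]|\le2h$. Take the points $[s]\times([h]+[h])$ and the lines with
$(z,w)\in[r]\times[h]$. There are at most $4m$ points and $2n$ lines, with
$rsh\ge(mn)^{2/3}/16$ incidences. Passing to random subsets completes the
proof.
\end{proof}

\section{Applications}\label{sec:applications}

Elekes's argument \cite{Ele} now gives a sum-product estimate with no
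restriction on the size of the set relative to the characteristic.

\begin{corollary}
Suppose that every finite proper subfield of $k$ has at most $q_0$ elements.
For every finite nonempty $A\subset k$,
\[
 \max\{|A+A|,|AA|\}\gtrsim_{q_0,\varepsilon}
 \min\bigl\{|A|^{5/4-\varepsilon},\ (|k||A|)^{1/2}\bigr\}.
\]
\end{corollary}

\begin{proof}
We may assume $0\notin A$. Put $N=|A|$, and let $M$ be the left side. Each of
the $N^2$ lines $y=c(x-c')$, with $c,c'\in A$, contains at least $N$ points of
$(A+A)\times AA$. Corollary~\ref{cor:few} gives
\[
 N^3\lesssim_{q_0,\varepsilon}(MN)^{4/3+2\varepsilon}+M^2+M^2N^2/|k|,
\]
and the estimate follows after adjusting $\varepsilon$.
\end{proof}

For comparison, Li and Roche-Newton \cite{LRN} obtained the exponent $12/11$,
up to logarithms, over general finite fields under a non-concentration
hypothesis. Bloom and Jones \cite{BJ} obtained $6/5-\varepsilon$ over
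$\F_q((t))$.

\appendix
\section{Transverse equations of controlled degree}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:transverse}]
The localization $\mathcal R$ at $\pp$ is a regular local ring of dimension
two. Since $df\ne0$ modulo $\pp$, its maximal ideal $\mathfrak m$ has
generators $f,h$. In the discrete valuation ring $\mathcal R/(f)$, the element
$g$ has finite order $\mu\ge1$. Choose a power $Q\ge\mu$ of $p$, and put
$c=\lceil Q/\mu\rceil$. Then $c\le Q\le c\mu<2Q$. The polynomial
$H:=f^{Q-1}g^c$ is congruent modulo $f^Q$ to a unit times $f^{Q-1}h^{c\mu}$.
Hence
\[
 H\in(f^Q,h^Q),\qquad H\notin(f^Q,h^{2Q}).
\]

The monomials $u^\alpha$ with all exponents less than $Q$ form a basis of the
polynomial ring over its subring of $Q$th powers. They also form a basis of
$\mathcal R$ over $\mathcal R^Q$. Write $H=\sum_\alpha H_\alpha^Qu^\alpha$.
Since $H\in\Pi(2QD)$, each $H_\alpha$ belongs to $\Pi(2D)$. The first
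membership above, with uniqueness of the expansion, gives
$H_\alpha\in\mathfrak m$ for every $\alpha$. The second shows that some
$H_\alpha$ is not in $(f,h^2)$.

Take $g'$ to be this $H_\alpha$. Then $f,g'$ form a basis of
$\mathfrak m/\mathfrak m^2$. Since $\bar k$ is perfect, the differential maps
$\mathfrak m/\mathfrak m^2$ injectively into
$\Omega_{\mathcal R/\bar k}\otimes\mathcal R/\mathfrak m$. Thus $df$ and $dg'$
are independent modulo $\pp$.
\end{proof}

\end{document}
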